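\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Ca}{\mathsf{C}}
\newcommand{\He}{\mathsf{U}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cg}{\check{\mf g}}
\newcommand{\cn}{\check{\mf n}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\title[Frobenius splitting and the Verlinde formula]{Frobenius splitting and the Verlinde formula for principal bundles in very good characteristic}
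\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected simple group other than $SL_2$ and $SL_3$, in odd very good characteristic. We prove that the stack of parabolic $G$-bundles on every smooth projective curve is Frobenius split. We deduce that dominant line bundles have no higher cohomology, that the Verlinde formula holds, and that the moduli space of semistable $G$-bundles is globally $F$-regular. This covers spin and symplectic groups of all ranks in every odd characteristic, and $E_8$ in every characteristic $p\geq 7$. The splitting comes from a solution of the Bethe equations, which we construct by moving arcs off the subregular singularity of the dual nilpotent cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a simply connected simple group over an algebraically closed field $k$, let $C$ be a smooth connected projective curve, and let $D\subseteq C$ be a finite set. Write $X_D$ for the stack of $G$-bundles on $C$ with a Borel reduction at each point of $D$. When $k=\mathbb C$, this stack behaves like a flag variety. The sections of a dominant line bundle form a space of conformal blocks \cite{LS}, whose dimension is given by the Verlinde formula \cite{TUY,Fa94}, and the higher cohomology vanishes by a theorem of C. Teleman \cite{Te}.

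For flag varieties the corresponding statements hold in characteristic $p$, and V. Mehta and A. Ramanathan \cite{MRn} explained this by showing that flag varieties are \emph{Frobenius split}: the map $\mc O\to F_*\mc O$ has a left inverse. It is natural to ask for the same on moduli of bundles. Mehta and T. Ramadas \cite{MR} proved Frobenius splitting for parabolic bundles of rank two on a generic curve, and conjectured it for every curve when the determinant is fixed. X. Sun and M. Zhou \cite{SZ23} treated rank $n$, for a generic curve with generic marked points and $p>3n$. Both proofs degenerate the curve, and so do not reach special curves.

A second group of results concerns the reduction of a fixed complex curve modulo sufficiently large primes. This is the setting of Mehta's report \cite{Me}, and of the theorems that moduli spaces are of globally $F$-regular type, due to Sun and Zhou \cite{SZ20} for vector bundles and to J. Wang and X. Wen \cite{WW} for symplectic and orthogonal bundles. Sun and Zhou conjecture in \cite{SZ20} that global $F$-regularity holds on every curve in characteristic $p$.

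In this paper we settle these questions for general $G$ and arbitrary $C$, under the following standing hypothesis.
\begin{itemize}
\item[(H)] The characteristic $p$ of $k$ is odd and very good for $G$, and $G\neq SL_2,SL_3$.
\end{itemize}
Explicitly, we require $p\nmid 2n$ for $SL_n$, $p\geq3$ in types $B$, $C$, $D$, $p\geq5$ in types $G_2$, $F_4$, $E_6$, $E_7$, and $p\geq7$ in type $E_8$.

\begin{thm}[\S\ref{ss:split}]\label{thm:A}
The stack $X_D$ is Frobenius split for every $C$ and $D$.
\end{thm}

\begin{thm}[\S\S\ref{ss:vanish} and \ref{ss:verlinde}]\label{thm:B}
Let $M$ be a dominant line bundle on $X_D$. Then $H^i(X_D,M)=0$ for $i>0$, and $\dim H^0(X_D,M)$ is given by the Verlinde formula.
\end{thm}

\begin{thm}[\S\ref{ss:vanish}]\label{thm:C}
For every nonzero section $c$ of a line bundle $M$ on $X_D$, the map $\mc O\to F^e_*M$, $1\mapsto c$, splits for some $e$. Hence the moduli space of semistable $G$-bundles on $C$ is globally $F$-regular, and in particular Cohen--Macaulay.
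\end{thm}

\begin{rmk}
The bound on $p$ does not grow with the Coxeter number. In types $B_{\geq3}$, $D$, $E$ and $F$, the primes excluded by (H) are exactly the torsion primes of $G$. We prove nothing at the excluded primes. Nor do we treat $SL_2$ and $SL_3$, for which Lemma \ref{lem:invariant} is unavailable; in particular the original rank two conjecture of \cite{MR} is not covered.
\end{rmk}

The proof of Theorem \ref{thm:A} has three parts. First, the Frobenius pushforward $\mc E$ of $\omega_{X_D}^{(1-p)/2}$, twisted by evaluation bundles, comes from a finite-dimensional representation of $G(\mc O(C\setminus D))$. This is a version of the Steinberg module argument of H. Andersen \cite{An} and W. Haboush \cite{Ha}. It remains to find a trivial summand in $\mc E$.

Second, a solution of the Bethe equations gives a vector in the fibre of $\mc E$ at a very unstable bundle, and a Hecke operator shows that there is a trivial summand. The vector is modelled on the Bethe vectors of B. Feigin, E. Frenkel and N. Reshetikhin \cite{FFR}. The operator is an analogue of the Hecke operators on half-densities of \cite{BD,EFK}, with the Cartier trace in place of integration.

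The third part, which is what allows small primes, is the existence of suitable solutions (Theorem \ref{thm:bethe}). We start from connections for the Langlands dual group whose $p$-curvature is regular nilpotent except at finitely many points, where it is subregular. Connections with nilpotent $p$-curvature are familiar from S. Mochizuki's work in rank two \cite{Mo}. The subregular singularity has a tame toric cover, on which the $p$-curvature can be moved off the singular point explicitly. The Bethe roots appear during this deformation.

\subsection{Plan of the paper}

Section \ref{s:prep} collects preparatory results on $\mc E$ and on stable parabolic bundles. Section \ref{s:bethe} constructs the solutions of the Bethe equations, and is independent of Section \ref{s:prep}. Section \ref{s:split} proves Theorem \ref{thm:A}, and Section \ref{s:apps} deduces Theorems \ref{thm:B} and \ref{thm:C}.

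\subsection{Notation and conventions}

Fix $T\subseteq B=TN\subseteq G$, with opposite unipotent group $N^-$. The roots of $B$ are positive. We write $\alpha_i$ and $\varpi_i$ ($1\le i\le r$) for the simple roots and fundamental weights, $\theta$ for the highest root, $h^\vee$ for the dual Coxeter number, $e_\alpha,f_\alpha,h_i$ for a Chevalley basis, and $x_\alpha$ for the root subgroups. We abbreviate $e_i=e_{\alpha_i}$ and $f_i=f_{\alpha_i}$. By (H), the Lie algebra $\mf g$ is simple, it has a nondegenerate invariant form, and its nonzero structure constants are units.

Line bundles on $X_D$ are classified by a level $\ell\in\mathbb Z$ and weights $\lambda_x$ for $x\in D$ \cite{LS,Fa03}. A line bundle is \emph{dominant} if $\ell\geq0$, each $\lambda_x$ is dominant and $\langle\lambda_x,\theta^\vee\rangle\leq\ell$. The anticanonical bundle has level $2h^\vee$ and weights $2\rho$.

If $D\neq\emptyset$, put $A=\mc O(C\setminus D)$ and let $\Fl_D$ be the product of the affine flag varieties at the points of $D$. Then $\Fl_D\to X_D$ is an \'etale locally trivial $G(A)$-torsor \cite{DS}. The ind-scheme $\Fl_D$ is the union of its Schubert varieties, which are normal and are resolved by Bott--Samelson towers of $\mathbb P^1$-bundles \cite{Fa03}.

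We write $F$ for the absolute Frobenius, and $P_{[e]}$ for its fibre over a point $e$ of a smooth stack $P$. If $E$ is a $T$-bundle or a $B$-bundle, $E_\mu$ is the line bundle of weight $\mu$. For a line bundle $M$ on $C$ and a divisor $Z=\sum n_xx$, we put $M|_Z=\bigotimes M_x^{n_x}$.

\section{Preparations}\label{s:prep}

In this section, we introduce the bundle $\mc E$ (\S\ref{ss:steinberg}) and give a criterion for a vector in its fibre to extend to a global section (\S\ref{ss:reps}). In \S\ref{ss:stable} we discuss stable parabolic bundles, which are needed only in Section \ref{s:apps}.

\subsection{The Steinberg bundle}\label{ss:steinberg}

Assume $D\neq\emptyset$, and put $X=X_D$ and $L=\omega_X^{(1-p)/2}$. Given representations $V_z$ of $G$ at finitely many points $z\notin D$, let $\mc V$ be the tensor product of the associated evaluation bundles on $X$.

\begin{prop}\label{prop:steinberg}
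The sheaf $\mc E=F_*(L\otimes\mc V)$ is a vector bundle, with fibre $H^0(X_{[E]},L\otimes\mc V)$ at $E$. Its pullback to $\Fl_D$ is trivial, so it is associated with a finite-dimensional representation $\bE$ of the ind-group $G(A)$.
\end{prop}
\begin{proof}
Let $X\to X'$ be the $\mathbb P^1$-bundle obtained by enlarging the Iwahori subgroup at a point of $D$ to a minimal parahoric subgroup. The bundle $L$ has degree $p-1$ on the fibres, and $\mc V$ is pulled back from $X'$. Factor $F$ as the relative Frobenius of $X/X'$ followed by the base change of the Frobenius of $X'$. Since $F_*\mc O_{\mathbb P^1}(p-1)$ is trivial, flat base change shows that each coherent sheaf $R^jF_*(L\otimes\mc V)$ is pulled back from $X'$.

Any two points of $X$ are joined by a chain of fibres of such maps. So all these sheaves have constant rank. They are therefore locally free, and their formation commutes with base change. By induction along the tower, $\mc E$ is trivial on every Bott--Samelson variety, and hence on every Schubert variety. Schubert varieties have only constant functions, so these trivialisations can be chosen compatibly.
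\end{proof}

\subsection{Representations of $G(A)$}\label{ss:reps}

In this subsection, $\bE$ is any finite-dimensional representation of $G(A)$.

\begin{lem}\label{lem:ideal}
There is a nonzero ideal $I\subseteq A$ such that $x_\alpha(I)$ acts trivially on $\bE$ for every root $\alpha$.
\end{lem}
\begin{proof}
The set of $a\in A$ for which $x_\alpha(a)$ acts trivially is an additive subgroup stable under $T$, hence a subspace. Its codimension is at most $\dim GL(\bE)$. Choose $a\neq0$ lying in all these subspaces. Every root is a sum $\alpha+\beta$ of two roots. For $b\in A$, the commutator of $x_\alpha(a)$ and $x_\beta(b)$ acts trivially. It is a product of elements of distinct root groups, including $x_{\alpha+\beta}(cab)$ with $c\in k^\times$. Comparing $T$-weights, starting from an extremal ray, we see that each factor acts trivially. So $I=aA$ works.
\end{proof}

\begin{lem}\label{lem:invariant}
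Suppose that $v\in\bE$ is fixed by $T$ and by $x_\alpha(A)$ for all non-simple positive roots $\alpha$. Then $v$ is $G(A)$-invariant. The same holds with the negatives of these roots.
\end{lem}
\begin{proof}
For each such $\alpha$, the vector $v$ is fixed by a Borel subgroup of the corresponding constant $SL_2$, hence by this $SL_2$. These subgroups generate $G$, because $G$ is not of type $A_1$ or $A_2$. So $v$ is fixed by $G$. Every root is conjugate to a non-simple positive one, so $v$ lies in the subspace $\bE^0$ fixed by all the groups $x_\alpha(A)$.

By the big cell decomposition, the formal group of $G(A)$ at the identity is generated by the formal root subgroups. Thus $\bE^0$ is the space of invariants of this formal group. It is therefore stable under $G(A)$, which acts on it in a locally constant way. This defines a locally constant sheaf on the \'etale site of $X$.

Let $S\subseteq C\setminus D$ be finite, put $A_S=\mc O(C\setminus(D\cup S))$, and let $\mathrm{Gr}_S$ be the product of the affine Grassmannians at $S$. Our sheaf becomes constant on the $G(A_S)$-torsor $\mathrm{Gr}_S\times\Fl_D\to X$, as Schubert varieties are simply connected. So the action on $\bE^0$ extends to a locally constant action of $G(A_S)$, and the connected groups $x_\alpha(A_S)$ act trivially. Every $k$-point of $G(A)$ is a product of elements of such groups for some $S$. Hence $G(A)$ acts trivially on $\bE^0$.
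\end{proof}

\subsection{Stable parabolic bundles}\label{ss:stable}

Let $M$ be a line bundle on $X_D$ of level $\ell>0$. Regard $\mu_x=\lambda_x/\ell$ as a rational coweight by means of the basic invariant form, and put
\[ m_x=\min\{\langle\alpha_1,\mu_x\rangle,\dots,\langle\alpha_r,\mu_x\rangle,\,1-\langle\theta,\mu_x\rangle\}. \]
Let $E_P$ be a reduction to a maximal parabolic with nilradical $\mf u$, in relative position $w_x$ to the flag at $x$. Its \emph{parabolic degree} is
\begin{equation}\label{eq:pardeg}
\deg E_P(\mf u)+\sum_{x\in D}\ \sum_{\alpha\in\Phi(\mf u)}\langle w_x^{-1}\alpha,\mu_x\rangle .
\end{equation}
Let $X^s(M)\subseteq X_D$ be the open substack where all these numbers are negative. We call $M$ \emph{generic} if every $m_x>0$ and the double sum in \eqref{eq:pardeg} is never an integer. The second condition excludes a locally finite set of hyperplanes, which we call \emph{walls}.

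\begin{prop}\label{prop:stable}
Let $M$ be generic.
\begin{enumerate}[(1)]
\item The complement of $X^s(M)$ has codimension at least $g(C)-1+\sum_x m_x$.
\item The stack $X^s(M)$ is a tame Deligne--Mumford stack. Its coarse space is projective, and a power of $M$ descends to an ample line bundle on it.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), let $c_x$ be the number of $\alpha\in\Phi(\mf u)$ with $w_x^{-1}\alpha>0$. The stack of parabolic bundles with a reduction of given type has dimension
\[ \dim X_D-\deg E_P(\mf u)-(g(C)-1)\dim\mf u-\textstyle\sum_x c_x. \]
Moreover $c_x-\sum_\alpha\langle w_x^{-1}\alpha,\mu_x\rangle\geq m_x\dim\mf u$. This gives the bound when \eqref{eq:pardeg} is nonnegative.

For (2), note that $X^s(M)$ depends only on the chamber of $M$, and that $M$ is a positive rational combination of classes in this chamber whose $\mu_x$ have denominators prime to $p$. So we may assume that the denominators are prime to $p$. Choose a cyclic cover $\tilde C\to C$ of genus at least two, with group $\Gamma$ of order prime to $p$, whose ramification indices along $D$ clear the denominators. Then $X_D$ is the stack of $\Gamma$-equivariant $G$-bundles on $\tilde C$ with local types $\mu_x$ along $D$ and trivial local types elsewhere \cite{TW,BS,PR}. The determinant bundle pulls back to a positive multiple of $M$, and \eqref{eq:pardeg} is a positive multiple of the degree of the corresponding $\Gamma$-invariant reduction \cite[\S2]{TW}. By uniqueness of the canonical reduction \cite{Be}, $X^s(M)$ is the preimage of $\Bun_G^{ss}(\tilde C)$.

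Let $\tilde E$ correspond to a point of $X^s(M)$. We claim that $\operatorname{ad}\tilde E$ has no nonzero $\Gamma$-invariant section $\xi$. Otherwise we can take $\xi$ semisimple or nilpotent. A semisimple $\xi$ has constant conjugacy class, so it gives an invariant reduction to a proper Levi subgroup. This gives two parabolic reductions of opposite degrees, contradicting stability.

If $\xi$ is nilpotent, we argue as in \cite{RR}. In very good characteristic, nilpotent orbits are separable, and the cocharacter $\nu$ associated with a nilpotent element is optimal \cite{Ja,Pr}. So the generic value of $\xi$ determines an invariant reduction to the parabolic $P(\nu)$, and $\xi$ is a section of the subbundle $\mf g_{\geq2}$. Optimality provides a semi-invariant on $\mf g_2$ that is nonzero on $\xi$ and whose character is a positive multiple of the dual of $\nu$. The line bundle of this character has a section, so has degree $\geq0$. This again contradicts stability.

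The claim shows that stabilisers are finite and \'etale. A Springer isomorphism would turn an automorphism of order $p$ into a nilpotent section, so their orders are prime to $p$.

Finally, $\Bun_G^{ss}(\tilde C)=[R/GL_n]$, where $R$ has a quasi-projective good quotient \cite{GLSS}. This quotient is projective, because semistable reduction for $G$-bundles on curves holds in every characteristic \cite{He08,He10}. Its polarisation pulls back to a positive multiple of the determinant bundle, as the Picard group has rank one. We can choose $R$ so that $\Gamma$ acts on it, commuting with $GL_n$. Then $X^s(M)$ is open and closed in $[R^{\Gamma'}/H]$, where $\Gamma'\subseteq\Gamma\times GL_n$ is the graph of a representation of $\Gamma$ and $H\subseteq GL_n$ is its centraliser. By \cite[Theorem 1.1]{BGM}, if a reductive group acts on an affine variety and $\Gamma'$ is a completely reducible subgroup, then the quotient of the $\Gamma'$-fixed locus by the normaliser is finite over the quotient of the variety. Our $\Gamma'$ is linearly reductive, so $R^{\Gamma'}/\!/H\to R/\!/GL_n$ is finite. This proves (2).
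\end{proof}

\section{Constructing Bethe data}\label{s:bethe}

In this section, we solve the Bethe equations. We state the result in \S\ref{ss:data}, set up the local theory in \S\S\ref{ss:opers} and \ref{ss:subreg}, and glue in \S\ref{ss:glue}.

\subsection{Bethe data}\label{ss:data}

Put $\Omega=\omega_C(D)$. We use the linear form of the Cartier operator on $\Omega^{1-p}$. In a local coordinate $t$ it is
\[ \Ca\Big(\sum c_nt^n\,(dt)^{1-p}\Big)=\sum c_{pn+p-1}\,t^{pn}. \]
It maps $\Omega^{1-p}$ onto the structure sheaf of the Frobenius twist $C'$ of $C$. Its kernel is a vector bundle $\mc B$ on $C'$. A regular section $s$ with $\Ca(s)=1$ does not vanish on $D$.

\begin{defn}
A \emph{Bethe datum} is a tuple of rational sections $s_1,\dots,s_r$ of $\Omega^{1-p}$, regular along $D$ and satisfying $\Ca(s_i)=1$, such that for every $y\in C$ the weight
\[ \lambda_y=\sum_i\ord_y(s_i)\,\varpi_i \]
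is either dominant or equal to $-\alpha_j$ for some $j$. In the second case, $y$ is a \emph{Bethe root of colour $j$}.
\end{defn}

Since $\Ca(s_j)$ has no pole, at a Bethe root of colour $j$ we have
\begin{equation}\label{eq:bethe}
s_j=t^{-2}\big(c+O(t^2)\big)(dt)^{1-p}.
\end{equation}
When $C=\mathbb P^1$, these are the Bethe equations of the Gaudin model.

\begin{thm}\label{thm:bethe}
There is a Bethe datum for every $C$ and $D$.
\end{thm}

\subsection{Opers on a disc}\label{ss:opers}

Let $\check G$ be the Langlands dual group, with Borel subgroups $\check B=\check T\check N$ and $\check B^-$. Grade $\cg=\bigoplus\cg_n$ by height. Let $\check e_i,\check f_i$ be simple root vectors, and let $\gamma_i$ be the coefficient of $\check e_i$ in an element of $\cn$. Put $\tau=t^p$. For a $k$-algebra $R$, an element $a\in\cg\otimes R[[\tau]]$ and $\sigma\in R[[t]]^r$, define connections
\[ \nabla_a=d+t^{p-1}a\,dt,\qquad \nabla^\sigma=d+\textstyle\sum_i\sigma_i\check e_i\,dt. \]
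Removing exact forms one height at a time gives a normal form
\begin{equation}\label{eq:normal}
\nabla^\sigma=g^{-1}\nabla_a\,g,\qquad g\in\check N(R[[t]]),\quad g(0)=1,\quad a\in\cn\otimes R[[\tau]],\quad \gamma_i(a)=\Ca(\sigma_i).
\end{equation}
This is functorial in $R$ if we choose primitives without terms $t^{pn}$. The element $e(\sigma)=a(0)$ is minus the $p$-curvature at $t=0$, and depends only on $\sigma$ modulo $t^p$.

An \emph{oper frame} for a connection $\nabla$ is an element $g\in\check G(R[[t]])$ such that
\[ g^{-1}\nabla g=d+\Big(\sum u_i\check e_i+b\Big)dt,\qquad u_i\in R[[t]]^\times,\quad b\in\check{\mf b}^-\otimes R[[t]]. \]
Suppose that $a$ takes values in $\cn$, and that an oper frame for $\nabla_a$ factors as $g=nb^-\in\check N\check B^-$. Then $n^{-1}\nabla_an$ has coefficients in both $\cn$ and $\cg_1+\check{\mf b}^-$. Hence
\begin{equation}\label{eq:miura}
n^{-1}\nabla_an=\nabla^s,\qquad s_i=u_i\,\alpha_i^\vee(b^-),\qquad \Ca(s_i)=\gamma_i(a).
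\end{equation}

\begin{lem}\label{lem:oper}
\begin{enumerate}[(1)]
\item If $\nabla$ is in oper form over $k$, then $Z\mapsto\nabla Z$ induces a surjection $\cn[[t]]\to(\cg/\cg_{\leq1})[[t]]\,dt$. In particular, an oper frame lifts along any deformation of the connection over an Artinian base.
\item In \eqref{eq:miura}, suppose that $g$ lies in the cell $\check N\dot s_j\check B^-$ of the $j$th simple reflection at some point. Then $\ord s_i=-\langle\alpha_j,\alpha_i^\vee\rangle$ at that point for all $i$.
\end{enumerate}
\end{lem}
\begin{proof}
In good characteristic, $\operatorname{ad}(\sum u_i\check e_i)\colon\cg_n\to\cg_{n+1}$ is onto for $n\geq1$ \cite[\S2]{Sp}. The remaining terms of $\nabla$ do not raise height, so (1) follows by descending induction on height.

For (2), the velocity of $g\check B^-$ is $\sum u_i\check e_i$ modulo the action of $\cn$. As $u_j\neq0$, the path crosses the cell transversally. So the torus part of $b^-$ is a unit times the value of the coroot $-\alpha_j$ of $\check G$ on a uniformiser.
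\end{proof}

\subsection{Subregular arcs}\label{ss:subreg}

Let $\mc N\subseteq\cg$ be the nilpotent cone. We use the following facts in very good characteristic \cite[\S\S5--6]{Sl}. A general element of $\cn\cap\{\gamma_j=0\}$ is subregular. The Springer fibre of a subregular element $e$ is a connected finite union of lines, and a line of type $j$ passes through the flag $h\check B$ exactly when $\gamma_j(\Ad(h^{-1})e)=0$. The completion of $\mc N$ at $e$ is the product of a smooth germ and a rational double point, for whose type $p$ is good.

By \cite{Ar}, such a double point has a Galois cover of degree prime to $p$, \'etale away from the singular point, of the form $\xi_1\xi_2=\xi_3^m$. The cover is trivial in type $A$, has degree two in type $D$, and is smooth ($m=1$) in type $E$.

Let $\mc P_j$ be the irreducible variety of $\sigma\in((k[t]/t^p)^\times)^r$ with $\gamma_j(e(\sigma))=0$. This equation says that $t^{p-1}$ does not occur in $\sigma_j$. Call a flag $h\check B$ \emph{almost opposite} to $\check B^-$ if $h^{-1}$ lies in $\check N\check B^-$ or in some $\check N\dot s_j\check B^-$. This is an open condition.

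\begin{lem}\label{lem:position}
For general $\sigma\in\mc P_i$, the element $e(\sigma)$ is subregular, and every flag in its Springer fibre is almost opposite to $\check B^-$.
\end{lem}
\begin{proof}
Perturb $\nabla^\sigma$ to first order by $t^{p-1}Z\,dt$, with $Z\in\cn$. By Lemma \ref{lem:oper}(1), the result can be gauged back to the form $\nabla^{\sigma'}$. Thus $(n,\sigma)\mapsto\Ad(n)e(\sigma)$ is a submersion to $\cn$, and the first assertion follows.

For $\sigma\in\mc P_j$, the line of type $j$ through $\check B$ consists of the flags $\exp(c\check f_j)\check B$, which are opposite to $\check B^-$, and one almost opposite flag at $c=\infty$. Conjugating by $\exp(-c\check f_j)$ and applying \eqref{eq:miura} modulo $t^p$ defines an action $\sigma\mapsto\sigma^c$ of $\mathbb G_a$ on $\mc P_j$. This is the reproduction procedure of \cite{MV}. Up to the sign of $c$, a computation in $SL_2$ gives
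\[ \sigma_l^c=\sigma_l\Big(1+c\int_0^t\sigma_j\,dt\Big)^{m_{l}},\qquad m_l=-\langle\alpha_j,\alpha_l^\vee\rangle. \]
For $l\neq j$, the function $\gamma_l$ on this line is a section of $\mc O(m_l)$, given by the coefficient of $t^{p-1}$ in $\sigma_l^c$. Since $m_l<p$, it has degree exactly $m_l$ in $c$ for general $\sigma$. So, for general $\sigma$, no other line of the Springer fibre meets this one at $c=\infty$.

It remains to propagate this from line to line. For adjacent $j$ and $l$, the action map $\mathbb G_a\times(\mc P_j\cap\mc P_l)\to\mc P_j$ is a dominant map between irreducible varieties of equal dimension. The same holds with $j$ and $l$ exchanged. So a dense $\mathbb G_a$-stable open set $O\subseteq\mc P_l$ meets $\mc P_j\cap\mc P_l$, and for general $\sigma\in\mc P_j$ all the points $\sigma^c\in\mc P_l$ belong to $O$. By induction on the length of a chain of lines, the property just proved holds for every line reached from the first one. The Springer fibre is connected and has boundedly many lines, so we are done.
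\end{proof}

We now move arcs off the singular locus, using a parameter $q$.

\begin{prop}\label{prop:move}
For each $i$ there are $\bar\sigma\in\mc P_i$ as in Lemma \ref{lem:position} and $d\geq1$ with the following properties. The element $e=e(\bar\sigma)$ has $\gamma_j(e)=1$ for $j\neq i$. Let $\kappa$ be a positive multiple of $d$, and let $\mc A_n$ be the set of arcs $a\in\cn\otimes k[[q,\tau]]/(q^n)$ with
\[ a\equiv e \pmod\tau,\qquad\gamma_i(a)=\tau^\kappa,\qquad\gamma_j(a)=1\quad(j\neq i). \]
Then there are compatible maps $\Phi\colon\mc A_n\to\mc N(k[[q,\tau]]/(q^n))$ such that
\begin{enumerate}[(1)]
\item $\Phi(a)\equiv a$ modulo $q$, and $\Phi(a+q^nb)\equiv\Phi(a)+q^nb$ modulo $q^{n+1}$ for $n\geq1$;
\item for $a\in\varprojlim\mc A_n$, the element $\Phi(a)$ is regular away from the closed point of $\Spec k[[q,\tau]]$.
\end{enumerate}
\end{prop}
\begin{proof}
Start with $\bar\sigma$ as in Lemma \ref{lem:position}. Let $\mc N'$ be the cover of the completion of $\mc N$ at $e$ described above, with coordinates $\xi_1,\xi_2,\xi_3$ and further coordinates on the smooth factor. Over this completion, the Springer resolution is the product of the smooth factor and a resolution of the double point. The strict transform of the image of $\{\xi_1\xi_2=0\}$ therefore meets the Springer fibre in finitely many points.

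Using the $\mathbb G_a$-action, we arrange that the flag $\check B$ is not one of these points and lies on only one line. Using $\check T$, we arrange that $\gamma_j(e)=1$ for $j\neq i$. These operations preserve the conclusion of Lemma \ref{lem:position}.

In the completion of $\cn$ at $e$, the non-regular locus is the smooth divisor $\gamma_i=0$. By Abhyankar's lemma, the map from this completion to $\mc N$ lifts to $\mc N'$ after adjoining $\zeta=\gamma_i^{1/d}$ for some $d$. By our choice of flag, $\xi_1$ and $\xi_2$ vanish only along $\zeta=0$. Replacing $d$ by $md$, we may assume that both are units times positive powers of $\zeta^m$.

An arc $a\in\mc A_n$ now lifts to $\mc N'$ by setting $\zeta=\tau^{\kappa/d}$. There are fixed $\beta_1,\beta_2>0$ such that the lift satisfies
\[ \xi_1=\tau^{m\beta_1}\cdot\text{unit},\qquad\xi_2=\tau^{m\beta_2}\cdot\text{unit},\qquad\xi_3=\tau^{\beta_1+\beta_2}\cdot\text{unit}. \]
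Define $\Phi(a)$ to be the image in $\mc N$ of
\[ \big(\xi_1(1+q\tau^{-\beta_1})^m,\ \xi_2,\ \xi_3(1+q\tau^{-\beta_1})\big), \]
with the other coordinates unchanged. This arc has no poles, and (1) is clear. Its first two coordinates vanish together only when $\tau=q=0$, which gives (2).
\end{proof}

\subsection{Gluing}\label{ss:glue}

The point of the following proof is that each $s_i$ may have a pole of arbitrarily high order, and this kills the obstruction to gluing.

\begin{proof}[Proof of Theorem \ref{thm:bethe}]
Choose distinct points $o_1,\dots,o_r\in C\setminus D$ with local coordinates, and attach to $o_i$ the data of Proposition \ref{prop:move} for the index $i$. Choose $\kappa$ divisible by all the integers $d$, and so large that
\begin{equation}\label{eq:H1}
H^1\big(C',\mc B(\kappa o_i-\textstyle\sum_jo_j)\big)=0\quad\text{for all }i.
\end{equation}
By \eqref{eq:H1}, there are sections $s_j^0$, regular outside the $o_i$ and satisfying $\Ca(s_j^0)=1$, whose expansions at $o_i$ are
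\[ (\sigma_1,\dots,\tau^{-\kappa}\sigma_i,\dots,\sigma_r),\qquad\sigma\equiv\bar\sigma\pmod{t^p}. \]
The normal form \eqref{eq:normal} of $\sigma$ gives an arc in $\mc A_1$ and an oper frame for it.

A \emph{local solution modulo $q^n$} at $o_i$ is a pair consisting of $a\in\mc A_n$ and an oper frame $g$ for $\nabla_{\Phi(a)}$, which reduces to this pair modulo $q$. Over $k((\tau))[q]/(q^n)$ the element $\Phi(a)$ is regular. So there is $h$ over this ring, unique up to $\check N$, such that $\Ad(h^{-1})\Phi(a)$ lies in $\cn$ and has all $\gamma_j=1$. The oper frame $h^{-1}g$ lies in the big cell, since this holds modulo $q$. Formula \eqref{eq:miura} now gives a tuple of Laurent series with Cartier transforms equal to $1$. We call it the \emph{boundary value} of $(a,g)$. For $n=1$ it is the expansion of $s^0$.

We construct, by induction on $n$, local solutions modulo $q^n$ together with sections $s_j$ on $C\setminus\{o_1,\dots,o_r\}$ that satisfy $\Ca(s_j)=1$ and expand to the boundary values. Given these modulo $q^n$, lift the local solutions using Lemma \ref{lem:oper}(1), and lift the $s_j$ trivially. At each $o_i$, the discrepancy is $q^n$ times a tuple of Laurent series killed by $\Ca$. By \eqref{eq:H1}, we can change the lifts of the $s_j$ so that this tuple becomes
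\[ (\dot\sigma_1,\dots,\tau^{-\kappa}\dot\sigma_i,\dots,\dot\sigma_r),\qquad\dot\sigma_j\in t^pk[[t]],\quad\Ca(\dot\sigma_j)=0. \]
Apply \eqref{eq:normal} to $\sigma+\epsilon\dot\sigma$ over the dual numbers. We get a first-order variation $(\dot a,\dot g)$ with $\dot a(0)=0$ and all $\gamma_j(\dot a)=0$. By Proposition \ref{prop:move}(1), adding $q^n(\dot a,\dot g)$ to the local solution gives another local solution. This changes the boundary value by exactly the discrepancy, which completes the induction.

Pass to the limit. By Proposition \ref{prop:move}(2), the coset $h\check N$ is defined on the punctured spectrum of $k[[q,\tau]]$. So the boundary values lie in the fraction field of $k[[q,t]]$. By the Grothendieck existence theorem, the $s_j$ are rational sections on $C_{k[[q]]}$.

Consider a geometric point of the generic fibre. If it does not specialise to any $o_i$, then all the $s_j$ are regular there. If it specialises to $o_i$, then $g$ specialises to $1$, and the flag $h\check B$ specialises into the Springer fibre of $e$. By Lemma \ref{lem:position}, $h^{-1}g$ lies in the big cell or in a cell $\check N\dot s_j\check B^-$. By \eqref{eq:miura} and Lemma \ref{lem:oper}(2), the weight at this point is $0$ or $-\alpha_j$.

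We have found a Bethe datum over an extension field of $k$. Spreading it out over a finitely generated $k$-algebra and specialising gives one over $k$.
\end{proof}

\section{The splitting theorem}\label{s:split}

In this section, we show that a Bethe datum gives a trivial summand of $\mc E$. We construct a vector in \S\ref{ss:vector}, construct a Hecke operator that does not kill it in \S\ref{ss:hecke}, and conclude in \S\ref{ss:split}.

Assume $D\neq\emptyset$ and fix a Bethe datum. Let $\Sigma$ be its set of Bethe roots, let $j(y)$ be the colour of $y\in\Sigma$, and put $n=|\Sigma|$. At each point $z$ with nonzero dominant weight, let $V_z$ be the simple module of highest weight $\lambda_z$. Form $\mc V$, $\mc E$ and $\bE$ as in \S\ref{ss:steinberg}.

\subsection{The Bethe vector}\label{ss:vector}

Let $Y=\Bun_B\to X$ be the map that uses the reduction to define the flags along $D$. Let $E$ be a $T$-bundle that is \emph{very positive}, meaning that $\deg E_\alpha\geq2g(C)+2n+|D|+2$ for all $\alpha>0$. Then $Y\to X$ is unramified at $E$. Its normal bundle is $\bN=H^1(C,(\mf g/\mf b)(-D))$. For $y\in\Sigma$, let $v_y\in\bN_E$ be the class of $f_{j(y)}t^{-1}$ at $y$. These vectors are linearly independent.

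On a smooth chart, let $x_1,\dots,x_c$ generate the ideal $\mc I$ of this branch of $Y$. On the Frobenius fibre, the annihilator of $\mc I$ is generated by $(x_1\cdots x_c)^{p-1}$. Multiplication by this monomial defines an isomorphism $\delta$ from the sections of
\[ \mc L\otimes\mc V,\qquad\mc L=L\otimes(\det\bN)^{1-p}, \]
on $Y_{[E]}$ to the sections of $L\otimes\mc V$ on $X_{[E]}$ killed by $\mc I$. The sections killed by $\mc I^{n+1}$ are combinations of derivatives of this monomial of order at most $n$. The terms of order $n$, evaluated at $E$, define a \emph{symbol} in $\mathrm{Sym}^n\bN_E\otimes\mc V_E$. It is taken modulo $p$th powers of vectors and up to a scalar.

\begin{prop}\label{prop:vector}
There is a $T$-invariant vector $f\in\mc E_E$ that is killed by $\mc I^{n+1}$ and whose symbol is $\prod_{y\in\Sigma}v_y$ times the highest weight vector of $\mc V_E$.
\end{prop}
\begin{proof}
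We first trivialise a line bundle on $Y$. Choose a rational $1$-form $\eta$ with no zero or pole on $\Sigma$. At each $y\in\Sigma$, choose the coordinate $t$ so that $\eta=(1+O(t^2))dt$. Put $Z=\divi\eta+D$ and $a_i=s_i/\eta^{1-p}$. Ignoring constant lines, Serre duality gives
\begin{equation}\label{eq:serre}
\mc L=\bigotimes_{\alpha>0}\Big(\det\RG(E_\alpha)\otimes\det\RG(E_{-\alpha}(-D))^{-1}\Big)^{(1-p)/2}\cong(E_\rho|_Z)^{p-1},
\end{equation}
where $E$ now varies over $Y$. Therefore
\begin{equation}\label{eq:weil}
\mc L\otimes\bigotimes_{y\in C}E_{\lambda_y}|_y\cong\bigotimes_iE_{\varpi_i}|_{\divi a_i}\cong\mc O_Y,
\end{equation}
the last step being Weil reciprocity. At a point $z$ with dominant weight, $E_{\lambda_z}|_z$ is the highest weight line in $V_z$. At a Bethe root, $E_{\lambda_y}|_y$ is the line spanned by $f_{j(y)}$ in $\mf g/\mf b$.

Let $P_m\to X$ classify trivialisations modulo $t^m$ at all points of $\Sigma$, and put $Q_m=Y\times_XP_m$. We work on the Frobenius fibres at the point given by $E$ with a $T$-trivialisation. For each $y\in\Sigma$, the affine Lie algebra acts on the sections of $L\otimes\mc V$ on these fibres, and the actions at different points commute. Elements of $\mf gt^{-1}$ take sections on $P_1$ to sections on $P_2$. The space $\mc E_E$ consists of the sections on $P_2$ killed by $\mf g$ and $\mf gt$ at every $y$.

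On $Q_1$, the Borel subgroup at $y$ is the conjugate of $B$ by a unique $n_y\in N^-$. Use the $n_y$ as frames to turn \eqref{eq:weil} into a section $\psi$ of $\mc L\otimes\mc V$ on $Q_1$. Write $\Ad(n_y)f_{j(y)}=\sum_{\alpha>0}c_{y,\alpha}f_\alpha$, and set
\[ f=\sum_{(\alpha_y)}\ \prod_{y\in\Sigma}(f_{\alpha_y}t^{-1})_y\ \ \delta\Big(\psi\prod_{y\in\Sigma}c_{y,\alpha_y}\Big). \]
This section is $T$-invariant, is killed by $\mc I^{n+1}$, and has the required symbol. It remains to prove that it is killed by $\mf g$ and $\mf gt$ at each $y$.

We apply the operator at $y$ first, and suppress the other points from the notation. Write $j=j(y)$. For a $\mf g$-valued section $w=\sum X_aw_a$ on $Q_1$, put $\Delta(w)=\sum(X_at^{-1})\,\delta(w_a)$. The map $\Delta$ is $\mf g$-equivariant, and $f=\Delta(\Ad(n_y)f_j\otimes\psi)$. The argument of $\Delta$ is invariant under $\mf b^-$. It is also $\mf g$-invariant modulo the moving Borel subalgebra. The $\mf b$-component of $\Ad(n_y^{-1})e_i$ lies in $e_i+\mf t$, so
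\[ e_if=\pm\delta_{ij}\,\Delta\big(\Ad(n_y)h_j\otimes\psi\big). \]
The right side vanishes by Lemma \ref{lem:flow} below. Hence $\mf g$ kills $f$. Finally, $f_\theta t$ commutes with $\mf n^-t^{-1}$ and kills sections on $P_1$, so it kills $f$. Since $f_\theta$ generates the adjoint representation, all of $\mf gt$ kills $f$.
\end{proof}

The next lemma is where the Bethe equations are used.

\begin{lem}\label{lem:flow}
We have $\Delta(\Ad(n_y)h_j\otimes\psi)=0$. This remains true if $\psi$ is multiplied by a function of the $n_{y'}$ for $y'\neq y$.
\end{lem}
\begin{proof}
Write $\Ad(n_y)h_j=h_j+\sum w_\alpha f_\alpha$, and extend the $w_\alpha$ to $T$-homogeneous functions on $P_1$. The vector field $\xi=h_jt^{-1}+\sum w_\alpha f_\alpha t^{-1}$ is tangent to the preimage of $Y$, because its polar part lies in the Borel subalgebra. So the expression in the lemma is
\[ \delta\Big(\xi\psi+\sum(f_\alpha t^{-1})(w_\alpha)\,\psi\Big)=\delta(\varphi\psi) \]
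for a function $\varphi$ on the Frobenius fibre of $Q_2$. Here $\xi$ acts on $\det\bN$ through its linearisation. The field $\xi$ preserves the $n_{y'}$, so the second assertion follows from the first.

Let $Q_T$ classify $T$-bundles with trivialisations modulo $t^2$ along $\Sigma$. Since $E$ is very positive, the map $Q_T\times N^-(k[t]/t^2)^\Sigma\to Q_2$ is smooth at our point. The function $\varphi$ is $T$-invariant, and $T$ contracts the second factor. It is thus enough to prove that $\varphi$ vanishes on $Q_T$.

Along $Q_T$ we have $w_\alpha=0$. The vector $f_\alpha t^{-1}$ is not tangent to $Q_1$, so we can choose the extensions with $(f_\alpha t^{-1})(w_\alpha)=0$ along $Q_T$. We must then show that $\xi\psi=0$ there. The flow of $\xi$ on $Q_T$ modifies the $T$-bundle at $y$ by $\alpha_j^\vee(1+\epsilon t^{-1})$, where $\epsilon^2=0$.

Let $M$ be a line bundle trivialised at $y$, and let $M_\epsilon$ be obtained by replacing the lattice $O=k[[t]]$ with $(1+\epsilon t^{-1})O$. Both lattices have colength one in $t^{-1}O$. Taking $t^{-1}$ as a basis of both quotients gives a \emph{standard} isomorphism
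\[ \det\RG(M)\cong\det\RG(M(y))\cong\det\RG(M_\epsilon). \]
We check that $\xi$ acts on all the determinants in \eqref{eq:serre} by standard isomorphisms, with $\epsilon$ scaled according to the weight.

For $L$, this is the definition of the action of $h_jt^{-1}=[e_j,f_jt^{-1}]$. Indeed, the determinant central extension is split over $\mf g[t^{-1}]$ by means of the complement $t^{-1}\mf g[t^{-1}]$ to $\mf g[[t]]$.

For $\bN$, take $M=E_{-\alpha}(-D)$ and $W=k((t))/H^0(C\setminus y,M)$. The linearisation of $\xi$ maps $H^1(M)=W/O$ to $H^1(M_\epsilon)$. It is induced by $v\mapsto v+\epsilon\,l(v)t^{-1}$, where $l$ is proportional to $dw_\alpha$ and extends the constant term on $O$. We arranged that $l(t^{-1})=0$. So this map fixes $t^{-1}$ and is the identity on $H^1(M(y))$. It therefore induces the standard isomorphism.

It remains to compare the standard isomorphisms with \eqref{eq:serre} and \eqref{eq:weil}. Changing the trivialisation of $M$ by a unit $1+c_1t+\cdots$ changes the standard isomorphism by $1\pm\epsilon c_1$, while passing from $M$ to $M(my)$ does not change it. For the form $dt$, Serre duality exchanges the standard isomorphism with the one defined using $tO$ and the bases $1$ and $1+\epsilon t^{-1}$. These two agree, as one sees in $\det(t^{-1}O/tO)$. Consequently \eqref{eq:serre} is invariant under the flow, because $\eta=(1+O(t^2))dt$.

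In \eqref{eq:weil}, only $E_{\varpi_j}$ moves. Its reciprocity isomorphism is induced by multiplication by $a_j$ on determinants of cohomology. By \eqref{eq:bethe} we have $a_j=t^{-2}(c+O(t^2))$, so this too is invariant. Hence $\xi\psi=0$.
\end{proof}

\subsection{A Hecke operator}\label{ss:hecke}

Let $I$ be as in Lemma \ref{lem:ideal}. By the Chinese remainder theorem, choose nonzero $\phi_i\in A$ that is a unit at the Bethe roots of colour $i$ and lies in $I\mc O_y$ at every other point $y$. Choose $h\in T(k(C))$ with $\alpha_i(h)=\phi_i^c$ for some $c>0$. The coweights $\nu_y=\ord_yh$, for $y\notin D$, are dominant. A non-simple positive root involves at least two simple roots, so
\begin{equation}\label{eq:h}
\alpha(h)\in I\ \text{ for non-simple }\alpha>0,\qquad\quad\langle\alpha_{j(y)},\nu_y\rangle=0\ \text{ for }y\in\Sigma.
\end{equation}
For a $T$-bundle $E$, define $E'$ by $E'_\mu=E_\mu(\sum\langle\mu,\nu_y\rangle y)$. If $E$ is trivial on $C\setminus D$, then so is $E'$, by means of $h$. The fibres $\mc E_E$ and $\mc E_{E'}$ are then both identified with $\bE$.

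\begin{prop}\label{prop:hecke}
There is a $T$-equivariant linear map $\He\colon\bE\to\bE$ with the following properties.
\begin{enumerate}[(1)]
\item For every root $\alpha$, we have $\He\circ x_\alpha(\alpha(h)b)=x_\alpha(b)\circ\He$ whenever $b$ and $\alpha(h)b$ lie in $A$.
\item Let $E$ be very positive and trivial on $C\setminus D$. If $f\in\mc E_{E'}$ is as in Proposition \ref{prop:vector}, then so is $\He f\in\mc E_E$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $H$ be the stack of modifications of relative position exactly $\nu_y$ at each $y\notin D$. It has smooth representable projections $\pi,\pi'\colon H\to X$, which send the modification above to $E$ and $E'$. Write $\mf g$ and $\mf g'$ for the two adjoint bundles. The relative tangent spaces of $\pi$ and $\pi'$ are $\mf g/(\mf g\cap\mf g')$ and $\mf g'/(\mf g\cap\mf g')$. They are dual under the residue pairing. Hence $\pi'^*\omega_X\cong\pi^*\omega_X\otimes\omega_\pi^2$, and
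\[ \pi'^*L\cong\pi^*L\otimes\omega_\pi^{1-p}. \]
Multiplication by $t^{\langle\lambda_z,\nu_z\rangle}$ at each $z$ gives a map $\pi'^*\mc V\to\pi^*\mc V$. At a modification of $T$-bundles, it is an isomorphism on highest weight lines. Using the relative Cartier trace of $\pi$, we obtain
\[ \pi'^*\mc E\longrightarrow F_*\pi'^*(L\otimes\mc V)\longrightarrow F_*\big(\pi^*(L\otimes\mc V)\otimes\omega_\pi^{1-p}\big)\longrightarrow\pi^*\mc E. \]

Modifying the trivial bundle on $C\setminus D$ by $h$ defines a map $\Fl_D\to H$. By Proposition \ref{prop:steinberg}, the composite above pulls back to a constant map $\He\colon\bE\to\bE$. It is equivariant for the automorphisms of the trivial bundle that are compatible with the modification. This gives $T$-equivariance and (1).

For (2), a $B$-bundle near $E$ has a unique modification of this type compatible with its reduction. This gives a section of $\pi$ over $Y$. Comparing codimensions, its image is the preimage under $\pi'$ of the branch of $Y$ through $E'$. This preimage is thus cut out by $x_1,\dots,x_c$ together with fibre coordinates $z_1,\dots,z_b$ for $\pi$. The trace extracts the coefficient of $(z_1\cdots z_b)^{p-1}$.

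It follows that $\He$ preserves the filtrations by annihilators of powers of $\mc I$. It acts on symbols through the surjection $\bN_{E'}\to\bN_E$ induced by the inclusions $E'_{-\alpha}\subseteq E_{-\alpha}$. By \eqref{eq:h}, this surjection sends $v_y$ to a nonzero multiple of $v_y$.
\end{proof}

\subsection{Proof of the splitting theorem}\label{ss:split}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A splitting pushes forward along a flag bundle, so we may assume $D\neq\emptyset$. Choose a Bethe datum by Theorem \ref{thm:bethe}, and a very positive $T$-bundle $E$ that is trivial on $C\setminus D$. Proposition \ref{prop:vector}, applied to $E''$, gives a $T$-invariant $f\in\bE$. By Proposition \ref{prop:hecke}(2), $\He^2f$ has nonzero symbol. Choose a $T$-invariant linear form $l$ on $\bE$ with $l(\He^2f)=1$, and put
\[ f_1=\He f,\qquad l_1=l\circ\He. \]

Let $\alpha$ be a non-simple positive root and let $b\in A$. By Proposition \ref{prop:hecke}(1) and \eqref{eq:h},
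\[ x_\alpha(b)f_1=\He\,x_\alpha(\alpha(h)b)f=f_1,\qquad l_1\circ x_{-\alpha}(b)=l\circ x_{-\alpha}(\alpha(h)b)\circ\He=l_1. \]
By Lemma \ref{lem:invariant}, applied to $\bE$ and to its dual, $f_1$ and $l_1$ are $G(A)$-invariant. They therefore descend to a section of $L\otimes\mc V$ and a map $F_*(L\otimes\mc V)\to\mc O_X$. Since $l_1(f_1)=1$, the composite
\[ F_*\mc O_X\xrightarrow{\ f_1\ }F_*(L\otimes\mc V)\xrightarrow{\ l_1\ }\mc O_X \]
is a Frobenius splitting.
\end{proof}

\section{Cohomology vanishing and the Verlinde formula}\label{s:apps}

We now deduce Theorems \ref{thm:B} and \ref{thm:C}. As in \cite{SZ20,SZ23}, we add marked points to make the unstable locus small. We then use the splitting to replace a given line bundle by a generic one.

\subsection{Vanishing and $F$-regularity}\label{ss:vanish}

Fix a dominant line bundle $M$ on $X_D$ and an integer $i\geq0$. Let $X_0$ be obtained from $X_D$ by adding many further marked points. Choose one more point $x$ and a maximal chain of parabolic subgroups $G=P_0\supset\dots\supset P_r=B$. Let $X_j\to X_0$ be the bundle of $P_j$-reductions at $x$, with canonical class $K_j$. Pullback along these flag bundles preserves cohomology. Every $X_j$ is Frobenius split, because $X_r$ is.

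Let $U_0\subseteq X_0$ be the stable locus of a generic class close to $-K_0$, and let $U_j\subseteq X_j$ be its preimage. By Proposition \ref{prop:stable}, these are smooth Deligne--Mumford stacks. If enough points have been added, their complements have codimension at least $i+2$. Removing a closed substack of this codimension does not change $H^i$ of a line bundle.

A splitting of $U_j$ is a section of $\omega_{U_j}^{1-p}$ with trace $1$. So for any line bundle $M'$ on $U_j$ we have split injections
\begin{equation}\label{eq:steps}
M'\longrightarrow F_*(M'^{\,p}),\qquad M'\longrightarrow F_*\big(M'^{\,p}\otimes\omega_{U_j}^{1-p}\big).
\end{equation}

\begin{lem}\label{lem:generic}
If enough points have been added, a sequence of steps \eqref{eq:steps}, on $U_0,\dots,U_r$ in turn, takes $M$ to a generic line bundle $M_1$ on $X_r$ for which the complement of $X^s(M_1)$ has codimension at least $i+2$.
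\end{lem}
\begin{proof}
Use the second kind of step on $U_0$ at time $1$, and on $U_j$ at time $e_j$, where $1\ll e_0\ll\dots\ll e_r$. Use the first kind at all other times. In additive notation, the result is a positive multiple of
\[ M-\frac{p-1}{p}K_0-\sum_{j=0}^r\frac{p-1}{p^{e_j}}K_j. \]
This class has positive level, and all its numbers $m_{x'}$ are positive. At the points added to form $X_0$, they are bounded below by a constant that depends only on $G$ and the level of $M$.

The differences $K_j-K_0$ span the space of weights at $x$, and no wall contains this space. Only finitely many walls come near $M-\frac{p-1}pK_0$. So the class lies on no wall if the $e_j$ increase rapidly enough. The codimension bound follows from Proposition \ref{prop:stable}(1).
\end{proof}

\begin{proof}[Proof of the vanishing in Theorem \ref{thm:B}]
Let $i>0$. Apply Lemma \ref{lem:generic}, followed by $e$ further steps of the first kind. We obtain an injection
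\[ H^i(X_D,M)\hookrightarrow H^i(U_r,M_1^{p^e})=H^i(X^s(M_1),M_1^{p^e}). \]
On a tame stack, pushforward to the coarse space is exact. So by Proposition \ref{prop:stable}(2) and Serre vanishing, the last group is zero for large $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We adapt the criterion of K. Smith \cite{Sm}. Apply Lemma \ref{lem:generic} to the trivial bundle with $i=0$, and let $\pi\colon U_r\to U_0$ be the projection. For every $e\geq0$, we get a section $s$ of $M_1^{p^e}$ such that the map $\mc O_{U_0}\to\pi_*F_*^{e'}M_1^{p^e}$, $1\mapsto s$, splits for some $e'$.

The stack $X^s(M_1)$ is smooth, quasi-compact and Deligne--Mumford. So for some $a$, evaluation at $c$ is a surjection $\mc Hom(F^a_*M,\mc O)\to\mc O$ on it. By Serre vanishing, this map becomes surjective on global sections after twisting by $M_1^{p^e}$ for large $e$. We obtain a map $F^a_*M\to M_1^{p^e}$ sending $c$ to $s$, and it extends across codimension two to $X_r$. Composing it with the splitting above splits $\mc O\to F_*^{a+e'}M$ on $U_0$. This splitting extends to $X_0$ and pushes forward to $X_D$.

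Now take $D=\emptyset$. An effective Cartier divisor on the moduli space pulls back to $\Bun_G^{ss}$, and its closure is a divisor on $\Bun_G$. The splitting along this divisor pushes forward to the moduli space. So the moduli space is globally $F$-regular, and hence Cohen--Macaulay \cite{Sm}.
\end{proof}

\subsection{The Verlinde formula}\label{ss:verlinde}

\begin{proof}[End of the proof of Theorem \ref{thm:B}]
We may assume $D\neq\emptyset$. Lift $C$, $D$ and $M$ to the Witt vectors $W$ of $k$, with fraction field $K$. By \cite{LS}, $H^0(X_K,M)$ is the space of conformal blocks, that is, the space of $\mf g\otimes A_K$-invariant vectors in $H^0(\Fl_{D,K},M)$. Its dimension is given by the Verlinde formula \cite{TUY,Fa94}.

The stack $X_W$ is smooth with irreducible special fibre. So $H^0(X_W,M)$ is a lattice in $H^0(X_K,M)$, and its reduction embeds in $H^0(X_k,M)$. This gives $\dim H^0(X_K,M)\leq\dim H^0(X_k,M)$.

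Conversely, since $H^1(X_k,M)=0$, every section on $X_k$ lifts to a compatible system of sections over the rings $W/p^m$. Schubert schemes are projective over $W$, so the pullback of this system is an element of $H^0(\Fl_{D,W},M)$. It is killed by $\mf g\otimes A_W$, since this holds modulo every power of $p$. Linearly independent sections on $X_k$ thus give linearly independent conformal blocks over $K$. This proves the opposite inequality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} H. H. Andersen, \emph{The Frobenius morphism on the cohomology of homogeneous vector bundles on $G/B$}, Ann. of Math. 112 (1980).
\bibitem{Ar} M. Artin, \emph{Coverings of the rational double points in characteristic $p$}, in Complex analysis and algebraic geometry, Iwanami Shoten, 1977.
\bibitem{BS} V. Balaji and C. S. Seshadri, \emph{Moduli of parahoric $\mc G$-torsors on a compact Riemann surface}, J. Algebraic Geom. 24 (2015).
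\bibitem{BGM} M. Bate, H. Geranios and B. Martin, \emph{Orbit closures and invariants}, Math. Z. 293 (2019).
\bibitem{Be} K. Behrend, \emph{Semi-stability of reductive group schemes over curves}, Math. Ann. 301 (1995).
\bibitem{BD} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.
\bibitem{DS} V. Drinfeld and C. Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995).
\bibitem{EFK} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023).
\bibitem{Fa94} G. Faltings, \emph{A proof for the Verlinde formula}, J. Algebraic Geom. 3 (1994).
\bibitem{Fa03} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).
\bibitem{FFR} B. Feigin, E. Frenkel and N. Reshetikhin, \emph{Gaudin model, Bethe ansatz and critical level}, Comm. Math. Phys. 166 (1994).
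\bibitem{GLSS} T. G\'omez, A. Langer, A. Schmitt and I. Sols, \emph{Moduli spaces for principal bundles in arbitrary characteristic}, Adv. Math. 219 (2008).
\bibitem{Ha} W. Haboush, \emph{A short proof of the Kempf vanishing theorem}, Invent. Math. 56 (1980).
\bibitem{He08} J. Heinloth, \emph{Semistable reduction for $G$-bundles on curves}, J. Algebraic Geom. 17 (2008).
\bibitem{He10} J. Heinloth, \emph{Addendum to ``Semistable reduction for $G$-bundles on curves''}, J. Algebraic Geom. 19 (2010).
\bibitem{Ja} J. C. Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie theory, Progr. Math. 228, 2004.
\bibitem{LS} Y. Laszlo and C. Sorger, \emph{The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).
\bibitem{Me} V. B. Mehta, \emph{Representations of algebraic groups and principal bundles on algebraic varieties}, Proc. ICM 2002; arXiv:math/0304327.
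\bibitem{MR} V. B. Mehta and T. R. Ramadas, \emph{Moduli of vector bundles, Frobenius splitting, and invariant theory}, Ann. of Math. 144 (1996).
\bibitem{MRn} V. B. Mehta and A. Ramanathan, \emph{Frobenius splitting and cohomology vanishing for Schubert varieties}, Ann. of Math. 122 (1985).
\bibitem{Mo} S. Mochizuki, \emph{A theory of ordinary $p$-adic curves}, Publ. Res. Inst. Math. Sci. 32 (1996).
\bibitem{MV} E. Mukhin and A. Varchenko, \emph{Critical points of master functions and flag varieties}, Commun. Contemp. Math. 6 (2004).
\bibitem{PR} G. Pappas and M. Rapoport, \emph{On tamely ramified $\mc G$-bundles on curves}, arXiv:2209.13457.
\bibitem{Pr} A. Premet, \emph{Nilpotent orbits in good characteristic and the Kempf--Rousseau theory}, J. Algebra 260 (2003).
\bibitem{RR} S. Ramanan and A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. 36 (1984).
\bibitem{Sl} P. Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, 1980.
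\bibitem{Sm} K. E. Smith, \emph{Globally $F$-regular varieties: applications to vanishing theorems for quotients of Fano varieties}, Michigan Math. J. 48 (2000).
\bibitem{Sp} T. A. Springer, \emph{Some arithmetical results on semi-simple Lie algebras}, Publ. Math. IH\'ES 30 (1966).
\bibitem{SZ20} X. Sun and M. Zhou, \emph{Globally $F$-regular type of moduli spaces}, arXiv:2001.11640.
\bibitem{SZ23} X. Sun and M. Zhou, \emph{Frobenius splitting of moduli spaces of parabolic bundles}, arXiv:2305.09135.
\bibitem{Te} C. Teleman, \emph{Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve}, Invent. Math. 134 (1998).
\bibitem{TW} C. Teleman and C. Woodward, \emph{Parabolic bundles, products of conjugacy classes and Gromov--Witten invariants}, Ann. Inst. Fourier 53 (2003).
\bibitem{TUY} A. Tsuchiya, K. Ueno and Y. Yamada, \emph{Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. 19 (1989).
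\bibitem{WW} J. Wang and X. Wen, \emph{On the moduli spaces of parabolic symplectic/orthogonal bundles on curves}, arXiv:2101.02383.
\end{thebibliography}

\end{document}
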